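\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,xspace,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\step}[1]{\noindent\raisebox{1.5pt}[10pt][0pt]{\tiny\framebox{$#1$}}\xspace}
\newcommand{\na}[1]{\|#1\|_a}
\newcommand{\nb}[1]{\|#1\|_b}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\err}{err}
\newcommand\AAA{\mathcal A}
\newcommand\BB{\mathcal B}
\newcommand\GG{\mathcal G}
\newcommand\HH{\mathcal H}
\newcommand\MM{\mathcal M}
\newcommand\Tau{\mathcal T}
\newcommand\UU{\mathcal U}
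\newcommand\WW{\mathcal W}
\newcommand\SSS{\mathcal S}
\newcommand\VV{\mathbb V}
\newcommand\TT{\mathbb T}
\newcommand\FF{\mathbb F}
\newcommand\Bi{\mathbb B}
\newcommand\RR{\mathbb R}

\title{Instance optimality of adaptive finite element methods\\ for eigenvalue problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the standard adaptive finite element method for second order elliptic eigenvalue problems is instance optimal: it is as accurate as any bisection mesh that has a fixed fraction of its number of elements. The result covers Lagrange elements of every degree in two and three dimensions, simple and multiple eigenvalues, and the unmodified maximum strategy with every parameter. The initial mesh need not be fine, and one bisection per marked element is enough. For D\"orfler's strategy with any parameter below one we obtain the same conclusion if the eigenvalue is simple or the coefficients are piecewise polynomial, and optimal rates in all cases.
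\end{abstract}

\section{Introduction and main result}\label{S:intro}

Eigenfunctions of elliptic operators are often singular at corners, edges and material interfaces. They are therefore commonly computed on locally refined meshes, generated by the iteration
\[
 \textsc{Solve $\to$ Estimate $\to$ Mark $\to$ Refine}.
\]
This article is concerned with the quality of these meshes for the problem
\[
 -\nabla\cdot(\AAA\nabla u)=\lambda\BB u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\]

Garau, Morin and Zuppa~\cite{GMZ} showed that the iteration, driven by the $j$-th discrete eigenpair, converges to an eigenvalue and to its set of eigenfunctions. Their theorem allows a coarse initial mesh, any multiplicity, minimal refinement and all the usual marking strategies, but it gives no error bound. Optimal algebraic rates were obtained for simple eigenvalues in~\cite{DXZ,CG}, and for multiple and clustered ones in~\cite{DHZ,Gal,BD}; see~\cite{WBY} for a recent non-selfadjoint version. These results assume a sufficiently fine initial mesh and D\"orfler's strategy with a sufficiently small parameter. For a multiple eigenvalue they mark according to a whole discrete cluster.

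More is known for Poisson's equation, where the theory of optimal rates goes back to~\cite{BDD,Ste07,CKNS}. Diening and Storn~\cite{DS} recently removed the smallness condition on D\"orfler's parameter. Li~\cite{Li} proved optimal rates for the maximum strategy under an interior node property, and optimal rates up to a logarithm when marked elements are bisected once. A stronger property is \emph{instance optimality}, which compares each computed mesh with every mesh of proportionally smaller cardinality. It was proved by Diening, Kreuzer and Stevenson~\cite{DKS} for a modified maximum strategy in two dimensions, and extended to higher degrees in~\cite{IP}. We know of no such result for the two standard strategies, for three dimensions, or for eigenvalue problems.

To state our result, let $\TT$ be the set of conforming bisection refinements of the initial mesh $\Tau_0$, and let $M(\lambda)$ be the set of normalized eigenfunctions for $\lambda$. For $\UU\in\TT$ let $\sigma(\UU)$ be the largest total error (energy error and oscillation) of the Ritz projections of these functions on $\UU$; the precise definition is~\eqref{E:sigma}. Distances between functions are taken in the energy norm.

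\begin{theorem}[Main Result]\label{T:intro}
Let $\Tau_k$ and $(\lambda_k,u_k)$ be generated by the loop of Section~\ref{S:loop}, using the maximum strategy with $\theta\in(0,1]$ or D\"orfler's strategy with $\theta\in(0,1)$. Let $\lambda$ be the eigenvalue to which $\lambda_k$ decreases.
\begin{enumerate}
\item[(a)] In the case of D\"orfler's strategy, suppose that $\lambda$ is simple or that $\AAA$ and $\BB$ are piecewise polynomial on $\Tau_0$. There is a constant $C$ such that, for all $k$ and all $\UU\in\TT$ with $C\,\#\UU\le\#\Tau_k$,
\[
 \lambda_k-\lambda\le\sigma(\UU)^2\qquad\text{and}\qquad \min_{m\le k}\dist(u_m,M(\lambda))\le\sigma(\UU).
\]
\item[(b)] In all cases, if $\min_{\#\UU\le N}\sigma(\UU)=O(N^{-s})$ for some $s>0$, then
\[
 \lambda_k-\lambda=O\big((\#\Tau_k)^{-2s}\big)\qquad\text{and}\qquad \min_{m\le k}\dist(u_m,M(\lambda))=O\big((\#\Tau_k)^{-s}\big).
\]
\item[(c)] Both minima can be replaced by $\dist(u_k,M(\lambda))$ if $\lambda$ is simple or if the meshsize tends to zero.
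\end{enumerate}
\end{theorem}

\begin{remark}
Some comments on the scope of the theorem and on its proof are in order.
\begin{itemize}
\item The algorithm is that of~\cite{GMZ}. It uses a single discrete eigenfunction, whatever the multiplicity. There is no fineness condition, no interior node property and no marking for oscillation.
\item The parameter ranges are complete: the excluded endpoints amount to refining uniformly or not at all.
\item The meshsize tends to zero, and $\lambda$ is the $j$-th eigenvalue, under the Non-Degeneracy Assumption of~\cite{GMZ}, which holds for the Laplacian. The same is true for arbitrary coefficients if one largest element is also bisected in each step.
\item For a simple eigenvalue of the Laplacian, the computed eigenvalue is at least as accurate as the one given by \emph{any} $\UU\in\TT$ with $C\,\#\UU\le\#\Tau_k$ (Corollary~\ref{C:eig}).
\item The proof also yields instance optimality of both strategies for source problems (Theorem~\ref{T:source}). In particular it removes the logarithm in~\cite{Li} in two and three dimensions.
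\item We use no contraction property of the loop. The argument has three steps:
 \begin{itemize}
 \item We bound the accumulated effect of all bisections on the indicators, without using cancellation between different bisections.
 \item We deduce a maximal inequality. It limits the number of elements whose indicator is large at \emph{some} iteration, even if $u_k$ keeps changing its direction within the eigenspace.
 \item We charge the marked elements to the bisections of a comparison mesh, each of which is charged a bounded number of times.
 \end{itemize}
\end{itemize}
\end{remark}

Section~\ref{S:problem} introduces the problem, the estimators and the algorithm. Section~\ref{S:limit} relates the discrete eigenpairs to the limiting eigenspace. The three steps above are carried out in Sections~\ref{S:incr}, \ref{S:max} and~\ref{S:count}. Section~\ref{S:main} contains the proof of the main result, its consequences and its limitations.

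\section{Problem statement and adaptive algorithm}\label{S:problem}

We describe in turn the continuous problem, its discretization, the estimators and the loop. Section~\ref{S:apost} also contains a decay estimate that is used throughout.

\subsection{Setting}

Let $\Omega\subset\RR^d$, $d\in\{2,3\}$, be a bounded polygonal or polyhedral Lipschitz domain with a conforming triangulation $\Tau_0$. The matrix $\AAA$ is symmetric, uniformly positive definite and Lipschitz on each element of $\Tau_0$. The function $\BB$ is measurable and lies between two positive constants. We set
\[
 a(u,v):=\int_\Omega\AAA\nabla u\cdot\nabla v,\qquad b(u,v):=\int_\Omega\BB uv,
\]
with induced norms $\na\cdot$ and $\nb\cdot$, and write $\|\cdot\|_D$ for the norm of $L^2(D)$. Unless stated otherwise, orthogonality refers to $a$.

\paragraph{Continuous eigenvalue problem.} An eigenpair $(\lambda,u)\in\RR\times H^1_0(\Omega)$ is a solution of
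\[
 a(u,v)=\lambda\,b(u,v)\quad\forall v\in H^1_0(\Omega),\qquad \nb u=1 .
\]
The set of all such $u$ for a given $\lambda$ is $M(\lambda)$. We list the eigenvalues as $0<\mu_1\le\mu_2\le\dots$ and fix a corresponding $a$-orthonormal basis $\psi_1,\psi_2,\dots$ of $H^1_0(\Omega)$. Comparison with the Laplacian on a cube gives $\mu_n\ge cn^{2/d}$. Since $d\le3$,
\begin{equation}\label{E:weyl}
 \sum_n\mu_n^{-2}<\infty .
\end{equation}

\subsection{Discrete problem}

We refine by newest vertex bisection, or by its three-dimensional analogue, and assume that $\Tau_0$ is labelled according to the matching condition of~\cite[Section~4]{Ste08}. This is not a fineness condition. It can always be met if $d=2$, and it can be met after one fixed subdivision if $d=3$~\cite{BDD,Ste08}.

Let $\FF$ consist of the elements of $\Tau_0$ and all their descendants. These simplices are uniformly shape regular, and we put $h_K:=|K|^{1/d}$. For $\Tau\in\TT$ we split $\FF$ into
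\[
 \FF(\Tau):=\{K\in\FF: K\text{ is contained in an element of }\Tau\},\qquad \Bi(\Tau):=\FF\setminus\FF(\Tau).
\]
Thus $\Bi(\Tau)$ consists of the $\#\Tau-\#\Tau_0$ simplices that were bisected to obtain $\Tau$. We write $\Tau\le\UU$ if $\Bi(\Tau)\subset\Bi(\UU)$, and denote by $\textsf{REFINE}(\Tau,\MM)$ the smallest conforming refinement of $\Tau$ in which all elements of $\MM\subset\Tau$ are bisected. We use the following known facts~\cite{BDD,Ste08,DKS,DST}.
\begin{itemize}
\item The union and the intersection of $\Bi(\Tau)$ and $\Bi(\UU)$ define meshes $\Tau\vee\UU$ and $\Tau\wedge\UU$ in $\TT$. Each element of $\Tau\wedge\UU$ belongs to $\Tau$ or to $\UU$.
\item The simplices of generation $n$ form a mesh $\GG_n\in\TT$.
\item If $\Tau\le\UU$, one can pass from $\Tau$ to $\UU$ within $\TT$ by \emph{elementary steps}. Such a step bisects all elements sharing one edge, at the midpoint of that edge.
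\item If $\Tau_{m+1}=\textsf{REFINE}(\Tau_m,\MM_m)$ for $0\le m<k$, then the \emph{closure estimate} holds:
\begin{equation}\label{E:closure}
 \#\Tau_k-\#\Tau_0\le C\sum_{m<k}\#\MM_m .
\end{equation}
\end{itemize}
Define $\UU^{(0)}:=\UU$ and $\UU^{(n+1)}:=\textsf{REFINE}(\UU^{(n)},\UU^{(n)})$, so that $\GG_r^{(n)}=\GG_{r+n}$. Any $\UU\in\TT$ is reached from $\Tau_0$ by marking at most $\#\Bi(\UU)$ elements. Hence~\eqref{E:closure} gives $\#\UU^{(n)}\le C^n\#\UU$.

Fix $\ell\ge1$. Let $\VV_\Tau\subset H^1_0(\Omega)$ be the space of continuous piecewise polynomials of degree $\le\ell$ on $\Tau$, and let $R_\Tau$ be the orthogonal (Ritz) projection onto it.

\paragraph{Discrete eigenvalue problem.} A discrete eigenpair $(\lambda_\Tau,u_\Tau)\in\RR\times\VV_\Tau$ is a solution of
\[
 a(u_\Tau,v)=\lambda_\Tau\,b(u_\Tau,v)\quad\forall v\in\VV_\Tau,\qquad\nb{u_\Tau}=1 .
\]
The $j$-th discrete eigenvalue $\lambda_{j,\Tau}$ is at least $\mu_j$, does not increase under refinement, and tends to $\mu_j$ when the meshsize tends to zero.

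In this section and in Section~\ref{S:incr}, the constants hidden in $\lesssim$ depend only on $\Omega$, $\Tau_0$, $\AAA$ and $\ell$.

\subsection{A posteriori error estimators}\label{S:apost}

We need the residual estimator for general source problems. Let $\Gamma$ be the union of the interior sides of $\Tau_0$. A \emph{load} is a pair $F=(f,g)\in L^2(\Omega)\times L^2(\Gamma)$, acting as the functional $v\mapsto\int_\Omega fv+\int_\Gamma gv$. We set $g=0$ off $\Gamma$. Loads with $g\neq0$ are needed only for Lemma~\ref{L:cutoff}.

\begin{definition}[Error estimators]
For $v\in\VV_\Tau$ let $J(v)$ be the jump of the normal flux, that is, the sum of the two outward normal components of $\AAA\nabla v$ on a side. For $K\in\FF(\Tau)$ we define
\[
 \eta(F,v;K)^2:=h_K^2\|f+\nabla\cdot(\AAA\nabla v)\|_K^2+h_K\|g-J(v)\|_{\partial K\cap\Omega}^2,\qquad |v|_K:=\eta(0,v;K).
\]
If $z\in H^1_0(\Omega)$ has a load, meaning that $a(z,\cdot)=F$, and if $\HH\subset\FF$, we put
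\[
 \eta_\Tau(z;K):=\eta(F,R_\Tau z;K),\qquad \eta_\Tau(z;\HH)^2:=\sum_{K\in\Tau\cap\HH}\eta_\Tau(z;K)^2,\qquad\eta_\Tau(z):=\eta_\Tau(z;\Tau).
\]
\end{definition}

The quantity $\eta(F,v;K)$ is a seminorm of $(F,v)$, and it does not depend on the mesh used to describe $v$. There is no jump inside $K$, so the children $K_1,K_2$ of $K$ satisfy
\begin{equation}\label{E:red}
 \eta(F,v;K_1)^2+\eta(F,v;K_2)^2\le2^{-1/d}\eta(F,v;K)^2 .
\end{equation}
Summing over generations and using inverse estimates we get, for $v\in\VV_\Tau$,
\begin{equation}\label{E:inv}
 \sum_{K\in\FF(\Tau)}\eta(F,v;K)^2\lesssim\sum_{K\in\Tau}\eta(F,v;K)^2,\qquad\sum_{K\in\FF(\Tau)}|v|_K^2\lesssim\na v^2 .
\end{equation}
For $\Tau\le\Tau_*$ we have
\begin{equation}\label{E:rel}
 \na{z-R_\Tau z}\lesssim\eta_\Tau(z),\qquad\na{R_{\Tau_*}z-R_\Tau z}\lesssim\eta_\Tau(z;\Tau\setminus\Tau_*),\qquad\eta_{\Tau_*}(z)\lesssim\eta_\Tau(z).
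\end{equation}
The first two are the usual global and localized upper bounds~\cite{CKNS}; in their proofs $g$ just becomes part of the jump residual. The third follows from them, \eqref{E:red} and~\eqref{E:inv}. If $g=0$ and $\AAA$, $f$ are piecewise polynomial on $\Tau$, the usual lower bound~\cite{Ver} has no oscillation term: for $v\in\VV_\Tau$,
\begin{equation}\label{E:eff}
 \sum_{K\in\Tau}\eta(F,v;K)^2\lesssim\na{z-v}^2,
\end{equation}
with a constant that also depends on the polynomial degrees.

For an eigenvalue $\lambda$ we measure the quality of $\UU\in\TT$ by
\begin{equation}\label{E:sigma}
 \sigma(\UU):=\sup_{u\in M(\lambda)}\eta_\UU(u).
\end{equation}
As is well known~\cite{CKNS}, $\eta_\UU(u)$ is equivalent to the sum of $\na{u-R_\UU u}$ and the oscillation.

The next lemma is a version of the lower diamond estimate of~\cite{DKS}.

\begin{lemma}[Common coarsening]\label{L:meet}
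Let $\Tau,\UU\in\TT$ and let $z$ have a load. Then
\begin{gather*}
 \na{z-R_{\Tau\wedge\UU}z}\lesssim\na{z-R_\Tau z}+\na{z-R_\UU z},\\
 \eta_{\Tau\wedge\UU}(z;\UU)\lesssim\na{z-R_\Tau z}+\eta_\UU(z),\qquad
 \eta_{\Tau\wedge\UU}(z)\lesssim\eta_\Tau(z)+\eta_\UU(z).
\end{gather*}
\end{lemma}

\begin{proof}
By Veeser's theorem~\cite{Vee}, on a Lipschitz domain $\na{z-R_\Tau z}^2$ is equivalent to the sum over $K\in\Tau$ of $\inf_{p\in\mathcal P_\ell}\|\nabla(z-p)\|_K^2$, uniformly in $\Tau\in\TT$. Since $\Tau\wedge\UU\subset\Tau\cup\UU$, the first bound follows. By~\eqref{E:inv}, $\eta_{\Tau\wedge\UU}(z;\UU)\lesssim\eta_\UU(z)+\na{R_\UU z-R_{\Tau\wedge\UU}z}$, which gives the second. Exchanging $\Tau$ and $\UU$ and adding gives the third.
\end{proof}

We now show that the elements of $\Tau$ lying several generations below another mesh carry little of the estimator.

\begin{theorem}[Decay of the indicators]\label{T:decay}
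There is $q\in(0,1)$ such that, for $\Tau,\UU\in\TT$, $n\ge0$ and $z$ with load $(f,g)$,
\begin{align}
 \eta_\Tau(z;\FF(\UU^{(n)}))&\lesssim q^n\big(\na{z-R_\Tau z}+\eta_\UU(z)\big),\label{E:decay1}\\
 \eta_\Tau(z;\FF(\UU^{(n)}))&\lesssim q^n\big(h\|f\|_\Omega+h^{1/2}\|g\|_\Gamma+\na{R_\Tau z}\big),\label{E:decay2}
\end{align}
where $h:=\max_{K\in\UU}h_K$. In particular, $\eta_{\UU^{(n)}}(z)\lesssim q^n\eta_\UU(z)$.
\end{theorem}

\begin{proof}
We apply the contraction argument of~\cite{CKNS} to the nested meshes $\SSS_n:=\Tau\wedge\UU^{(n)}$. Put
\[
 s_n:=\eta_{\SSS_n}(z;\UU^{(n)}),\qquad t_n:=\na{R_\Tau z-R_{\SSS_n}z}.
\]
Since $\SSS_n\setminus\Tau\subset\UU^{(n)}$, \eqref{E:rel} gives $t_n\lesssim s_n$. The set $\SSS_n\cap\UU^{(n)}$ consists of those elements of $\UU^{(n)}$ that contain an element of $\Tau$. Hence each element of $\SSS_{n+1}\cap\UU^{(n+1)}$ is a proper descendant of an element of $\SSS_n\cap\UU^{(n)}$. By~\eqref{E:red}, \eqref{E:inv} and orthogonality,
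\[
 s_{n+1}\le2^{-1/(2d)}s_n+C(t_n^2-t_{n+1}^2)^{1/2}.
\]
Young's inequality yields $c,C'>0$ with $s_{n+1}^2+C't_{n+1}^2\le(1-c)s_n^2+C't_n^2$. As $t_n\lesssim s_n$, the right-hand side is at most $q^2(s_n^2+C't_n^2)$ for some $q<1$. Therefore $s_n+t_n\lesssim q^ns_0$.

Each $K\in\Tau\cap\FF(\UU^{(n)})$ lies in an element of $\SSS_n\cap\UU^{(n)}$, so $\eta_\Tau(z;\FF(\UU^{(n)}))\lesssim s_n+t_n$. Bounding $s_0$ by Lemma~\ref{L:meet} gives~\eqref{E:decay1}. Bounding it by~\eqref{E:inv} and $\na{R_{\SSS_0}z}\le\na{R_\Tau z}$ gives~\eqref{E:decay2}. For the last claim take $\Tau=\UU^{(n)}$.
\end{proof}

\begin{corollary}[Small elements]\label{C:small}
There is $\alpha>0$ with the following property. If $w\in\VV_\Tau$ is the Galerkin solution for the load $(f,g)$, $0<\rho\le2\diam\Omega$ and $t>0$, then
\[
 \sum_{K\in\FF(\Tau),\ h_K\le t\rho}|w|_K^2\lesssim t^{2\alpha}N^2,\qquad N:=\rho\|f\|_\Omega+\rho^{1/2}\|g\|_\Gamma+\na w .
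\]
\end{corollary}

\begin{proof}
Choose $r$ such that the elements of $\GG_r$ have size comparable to $\rho$. Use $|w|_K\le\eta(F,w;K)+\eta(F,0;K)$, \eqref{E:decay2} with $\UU=\GG_r$, and~\eqref{E:red}. They show that the elements of $\Tau$ of generation $\ge r+n$, with all their descendants, contribute $\lesssim(q^{2n}+2^{-n/d})N^2$. By~\eqref{E:red} and~\eqref{E:inv}, the descendants of generation $\ge r+2n$ of the other elements contribute $\lesssim2^{-n/d}N^2$. This proves the claim for small $t$, since $h_K\le c\,2^{-2n/d}\rho$ forces generation $\ge r+2n$. For the remaining $t$ use~\eqref{E:inv}.
\end{proof}

\subsection{Adaptive loop}\label{S:loop}

Fix $j\le\dim\VV_{\Tau_0}$. Starting with $k=0$, the algorithm repeats the following steps.
\begin{enumerate}
\item[(1)] \textsf{SOLVE}: compute $\lambda_k:=\lambda_{j,\Tau_k}$ and any corresponding discrete eigenfunction $u_k$.
\item[(2)] \textsf{ESTIMATE}: compute $\eta_k(K):=\eta((\lambda_k\BB u_k,0),u_k;K)$ for $K\in\Tau_k$.
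\item[(3)] \textsf{MARK}: select a nonempty set $\MM_k\subset\Tau_k$.
\item[(4)] \textsf{REFINE}: set $\Tau_{k+1}:=\textsf{REFINE}(\Tau_k,\MM_k)$.
\end{enumerate}
We write $R_k:=R_{\Tau_k}$, $\eta_k(\HH)^2:=\sum_{K\in\Tau_k\cap\HH}\eta_k(K)^2$ and $\eta_k:=\eta_k(\Tau_k)$. We have $\eta_k=0$ exactly when $(\lambda_k,u_k)$ solves the continuous problem. The loop then stops, and we assume that this never happens.

The marking is described through its threshold $\tau_k:=\min_{K\in\MM_k}\eta_k(K)$. We assume that, for some $\gamma\in(0,1]$ and all $k$,
\begin{gather}
 \gamma\,\eta_k(K)\le\tau_k\qquad\forall K\in\Tau_k\setminus\MM_k,\label{E:M1}\\
 \gamma^2\eta_k^2\le\sum_{K\in\Tau_k}\min\{\eta_k(K),\tau_k\}^2 .\label{E:M2}
\end{gather}
Both conditions follow from the stronger one
\begin{equation}\label{E:M3}
 \gamma\max_{K\in\Tau_k}\eta_k(K)\le\tau_k .
\end{equation}
The \emph{maximum strategy} marks all $K$ with $\eta_k(K)\ge\theta\max_{K'}\eta_k(K')$, and satisfies~\eqref{E:M3} with $\gamma=\theta$. \emph{D\"orfler's strategy} collects elements in decreasing order of their indicators until $\eta_k(\MM_k)\ge\theta\eta_k$. The unmarked elements and the last marked one then have indicators $\le\tau_k$, whose squares add up to more than $(1-\theta^2)\eta_k^2$. Thus~\eqref{E:M1} and~\eqref{E:M2} hold with $\gamma^2=1-\theta^2$.

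We also allow an optional \emph{safeguard} in the spirit of~\cite{BHP}: in step~(4), one element of maximal size may be bisected in addition to $\MM_k$. This at most doubles the constant in~\eqref{E:closure} and affects nothing else below. Note that the sets $\MM_k$ are pairwise disjoint subsets of $\FF$.

\section{Convergence to a limiting eigenspace}\label{S:limit}

In this section we regard $u_k$ as the Ritz projection of a function close to an eigenspace. Define $z_k\in H^1_0(\Omega)$ and $e_k$ by
\[
 a(z_k,\cdot)=\lambda_k\,b(u_k,\cdot),\qquad e_k:=z_k-u_k .
\]
Then $u_k=R_kz_k$, $\eta_k(K)=\eta_{\Tau_k}(z_k;K)$, and
\begin{equation}\label{E:spec}
 a(e_k,\psi_n)=(\lambda_k/\mu_n-1)\,a(u_k,\psi_n).
\end{equation}
From now on, except in Section~\ref{S:incr}, hidden constants may also depend on $\BB$, $\gamma$, $\lambda_0$, and the numbers $\lambda$ and $C_*$ of the next theorem. In particular $0<\na{e_k}\lesssim\eta_k\lesssim1$. The convergence in this theorem is due to~\cite{GMZ}; Theorem~\ref{T:decay} gives a short proof.

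\begin{theorem}\label{T:conv}
We have $\eta_k\to0$, and $\lambda_k$ decreases to an eigenvalue $\lambda$. If $E$ is its eigenspace and $P$ is the orthogonal projection onto $E$, then
\[
 C_*:=\sup_k\frac{\na{u_k-Pu_k}}{\na{e_k}}<\infty .
\]
\end{theorem}

\begin{proof}
By~\eqref{E:decay2} with $\UU=\Tau_0$, $\eta_k(\FF(\GG_n))\le Cq^n$ for all $k$ and $n$. For fixed $n$ the set $\Bi(\GG_n)$ is finite, so $\MM_k\subset\FF(\GG_n)$ for large $k$. Hence $\tau_k\to0$, and~\eqref{E:M1} gives $\eta_k(\Bi(\GG_n))\to0$. Thus $\limsup_k\eta_k\le Cq^n$ for every $n$, so $\eta_k\to0$ and $\na{e_k}\to0$.

Since $\na{u_k}^2\ge\mu_1$, \eqref{E:spec} implies $\min_n|\lambda_k/\mu_n-1|\to0$. The monotone limit $\lambda$ is therefore an eigenvalue. For large $k$ the factors $|\lambda_k/\mu_n-1|$ with $\mu_n\ne\lambda$ are uniformly bounded from below, and~\eqref{E:spec} bounds the quotient. For the finitely many other $k$ it is finite.
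\end{proof}

\begin{lemma}[Splitting]\label{L:split}
There holds
\begin{equation}\label{E:errors}
 \na{Pe_k}\lesssim\lambda_k-\lambda\lesssim\na{e_k}^2,\qquad\dist(u_k,M(\lambda))\lesssim\na{e_k}.
\end{equation}
Moreover $z_k=v_k+\zeta_k$, where $v_k\in E$, $\na{v_k}\lesssim1$, and $a(\zeta_k,\cdot)=b(w_k,\cdot)$ with $\na{w_k}\lesssim\na{e_k}$. For all $\Tau,\UU\in\TT$ and $n\ge0$,
\begin{gather}
 \eta_\Tau(\zeta_k;\FF(\GG_n))\lesssim q^n\na{e_k},\qquad\eta_\UU(z_k)\lesssim\sigma(\UU)+\na{e_k},\label{E:zeta}\\
 \eta_k(\FF(\UU^{(n)}))\lesssim q^n\big(\sigma(\UU)+\na{e_k}\big).\label{E:conc}
\end{gather}
If $\lambda$ is simple and $u\in M(\lambda)$, then
\begin{equation}\label{E:simple}
 \eta_\Tau(u)\lesssim\eta_k\qquad\forall\,\Tau\ge\Tau_k .
\end{equation}
\end{lemma}

\begin{proof}
The projection $P$ is also $b$-orthogonal. Therefore
\[
 \lambda_k-\lambda=\na{u_k-Pu_k}^2-\lambda\nb{u_k-Pu_k}^2,\qquad 0\le1-\nb{Pu_k}\le\nb{u_k-Pu_k},
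\]
and $Pe_k=(\lambda_k/\lambda-1)Pu_k$ by~\eqref{E:spec}. With Theorem~\ref{T:conv} this proves~\eqref{E:errors}. Take $v_k:=Pz_k=(\lambda_k/\lambda)Pu_k$ and $w_k:=\lambda_k(u_k-Pu_k)$. The first bound in~\eqref{E:zeta} is~\eqref{E:decay2} with $\UU=\Tau_0$, and its case $n=0$ gives the second. Then~\eqref{E:conc} follows from~\eqref{E:decay1}.

If $\lambda$ is simple, choose the sign of $u$ so that $\na{u_k-u}\lesssim\na{e_k}$. The load $\BB(\lambda_ku_k-\lambda u)$ of $z_k-u$ has $L^2$-norm $\lesssim\na{e_k}$. By~\eqref{E:decay2}, $\eta_{\Tau_k}(z_k-u)\lesssim\eta_k$, and~\eqref{E:simple} follows from~\eqref{E:rel}.
\end{proof}

\section{Summability of Galerkin increments}\label{S:incr}

A bisection changes the discrete solution, and with it the indicators, in the whole domain. When many such changes are added, orthogonality alone loses a logarithm, as in~\cite{Li}. The following theorem avoids this loss.

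Throughout the section, $\Tau^0\le\dots\le\Tau^I$ is a chain of elementary steps in $\TT$. For $1\le i\le I$, $\varphi_i\in\VV_{\Tau^i}$ is orthogonal to $\VV_{\Tau^{i-1}}$ and satisfies $\na{\varphi_i}\le1$. In particular the $\varphi_i$ are pairwise orthogonal.

\begin{theorem}[Summability]\label{T:incr}
There is $p_0>2$ such that, for $2\le p\le p_0$ and every finite $\HH\subset\FF$,
\[
 \sum_{i=1}^I\Big(\sum_{K\in\HH\cap\FF(\Tau^i)}|\varphi_i|_K\Big)^p\lesssim\#\HH .
\]
\end{theorem}

We first fix some notation. Let $x_i$ be the vertex created in step $i$, and let $\omega_i$ be the union of the elements of $\Tau^i$ containing it. A function of $\VV_{\Tau^i}$ that is constant on $\omega_i$ belongs to $\VV_{\Tau^{i-1}}$. All radii $\rho$ are integer powers of two, and $\rho_i$ is the smallest one that is at least the length of the edge bisected in step $i$.

By shape regularity, a vertex of a mesh has distance $\gtrsim h_K$ from each element $K$ that does not contain it. Indeed, the sum of the hat functions at the vertices of $K$ has Lipschitz constant $\lesssim h_K^{-1}$. Likewise, $x_i$ has distance $\gtrsim\rho_i$ from all other vertices of $\Tau^i$. Consequently,
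\begin{gather}
 \diam K\lesssim\rho_i+\dist(K,x_i)\qquad\forall K\in\FF(\Tau^i),\label{E:grading}\\
 \#\{i:x_i\in Q,\ \rho_i\ge\rho\}\lesssim1\qquad\text{for each cube $Q$ of side $\rho$}.\label{E:sep}
\end{gather}
We extend $\varphi_i$ by zero and measure its energy away from $x_i$ by
\[
 X_i(\rho):=\|\nabla\varphi_i\|_{\RR^d\setminus B(x_i,\rho)}\quad\text{if }\rho>\rho_i,\qquad X_i(\rho):=\|\nabla\varphi_i\|_{\Omega}\quad\text{if }\rho\le\rho_i .
\]
The proof of the next lemma uses superapproximation, as in local energy estimates (see~\cite{DGS}).

\begin{lemma}[Cut-off]\label{L:cutoff}
There is a power of two $L>2$ with the following property. Let $\rho\ge\rho_i$, $D:=\{2\rho<|x-x_i|<L\rho\}$ and $Y:=\rho^{-1}\inf_{c\in\RR}\|\varphi_i-c\|_D$. Then
\begin{equation}\label{E:cacc}
 X_i(L\rho)^2\lesssim Y\,\|\nabla\varphi_i\|_D\lesssim\|\nabla\varphi_i\|_D^2,
\end{equation}
and for all $t>0$,
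\begin{equation}\label{E:far}
 \sum_{\substack{K\in\FF(\Tau^i),\ h_K\le t\rho\\ \dist(K,x_i)>L\rho}}|\varphi_i|_K^2\lesssim t^{2\alpha}X_i(\rho)^2 .
\end{equation}
For $\rho=\rho_i$, \eqref{E:far} holds without the restriction on $\dist(K,x_i)$.
\end{lemma}

\begin{proof}
\step1 We may assume $\rho\le2\diam\Omega$, since otherwise the left-hand sides vanish. By~\eqref{E:grading} we can fix $\Lambda$, and then $L$, so large that $\omega_i\subset B(x_i,\Lambda\rho)$ and that $D$ contains the union $\omega$ of the elements of $\Tau^i$ meeting $\{\Lambda\rho\le|x-x_i|\le2\Lambda\rho\}$.

If the closed ball $\overline B(x_i,2\Lambda\rho)$ lies in $\Omega$, let $c$ be the mean of $\varphi_i$ over $D$. Otherwise let $c:=0$. In the second case $\varphi_i$ vanishes on a fixed fraction of $D$ if $L$ is large, because $|B(y,r)\setminus\Omega|\gtrsim r^d$ for all $y\in\partial\Omega$ and $r>0$. In both cases, by Poincar\'e's inequality, $v:=\varphi_i-c$ satisfies
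\[
 \rho^{-1}\|v\|_D\lesssim Y\lesssim N:=\|\nabla\varphi_i\|_D .
\]
Let $\chi$ be smooth, with $\chi=0$ on $B(x_i,\Lambda\rho)$, $\chi=1$ outside $B(x_i,2\Lambda\rho)$, and $|\nabla^r\chi|\lesssim\rho^{-r}$ for $0\le r\le\ell+1$. With the Lagrange interpolant $\mathcal I$ on $\Tau^i$, set
\[
 w:=c+\mathcal I(\chi v).
\]
Then $w\in\VV_{\Tau^i}$, and $w=\varphi_i$ outside $B(x_i,L\rho)$.

\step2 Let $\psi\in\VV_{\Tau^i}$ or $\psi=w-c$. Then $\mathcal I(\chi\psi)$, respectively $\mathcal I(\chi\psi)+c$, belongs to $\VV_{\Tau^i}$ and is constant on $\omega_i$. Hence $a(v,\mathcal I(\chi\psi))=0$, and the product rule gives
\begin{equation}\label{E:comm}
 a(w,\psi)=a(\mathcal I(\chi v)-\chi v,\psi)+a(v,\chi\psi-\mathcal I(\chi\psi))-\int_\Omega\psi\,\AAA\nabla v\cdot\nabla\chi+\int_\Omega v\,\AAA\nabla\chi\cdot\nabla\psi .
\end{equation}
Only elements $K\subset\omega$ contribute to the right-hand side, and they satisfy $h_K\lesssim\rho$. For a polynomial $\pi$ of degree $\le\ell$, interpolation and inverse estimates yield
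\[
 \|\nabla(\chi\pi-\mathcal I(\chi\pi))\|_K\lesssim h_K^\ell\sum_{r=1}^{\ell+1}\rho^{-r}\|\nabla^{\ell+1-r}\pi\|_K\lesssim\frac{h_K}\rho\big(\|\nabla\pi\|_K+\rho^{-1}\|\pi\|_K\big).
\]
Since $h_K\|\nabla\psi\|_K\lesssim\|\psi\|_K$, the first three terms on the right of~\eqref{E:comm} are bounded in modulus by $C\rho^{-1}N\|\psi\|_\omega$.

For $\psi=w-c=\mathcal I(\chi v)$ we have $\|\psi\|_\omega\lesssim\|v\|_\omega\lesssim\rho Y$. Thus $\na w^2\lesssim NY+Y\na w$, and so $\na w^2\lesssim NY$. This proves~\eqref{E:cacc}.

\step3 Now let $\psi\in\VV_{\Tau^i}$. By the Riesz theorem, the first three terms in~\eqref{E:comm} add up to $\int_\Omega f_1\psi$ for some $f_1$ with $\rho\|f_1\|_\Omega\lesssim N$. On each $K_0\in\Tau_0$ the field $G:=v\,\AAA\nabla\chi$ satisfies
\[
 \rho^{1/2}\|G\|_{\partial K_0}\lesssim\|G\|_{K_0}+\rho\|\nabla G\|_{K_0}\lesssim N .
\]
Integrating the last term of~\eqref{E:comm} by parts on each $K_0$, we see that $w$ is the Galerkin solution for a load with $\rho\|f\|_\Omega+\rho^{1/2}\|g\|_\Gamma\lesssim N$. Also $\na w\lesssim N\le X_i(\rho)$, and $|w|_K=|\varphi_i|_K$ if $\dist(K,x_i)>L\rho$. Corollary~\ref{C:small} gives~\eqref{E:far}.

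\step4 Let $\mathcal I'$ be the Lagrange interpolant on $\Tau^{i-1}$. For $\psi\in\VV_{\Tau^i}$ the function $\psi-\mathcal I'\psi$ is supported in $\omega_i$, so
\[
 |a(\varphi_i,\psi)|=|a(\varphi_i,\psi-\mathcal I'\psi)|\lesssim\rho_i^{-1}X_i(\rho_i)\|\psi\|_{\omega_i}.
\]
Hence $\varphi_i$ is itself the Galerkin solution for a load $(f,0)$ with $\rho_i\|f\|_\Omega\lesssim X_i(\rho_i)$. The last claim follows from Corollary~\ref{C:small}.
\end{proof}

The second estimate below is the central one. However many bisections take place in a cube, their increments together have bounded energy at the scale of that cube. It is proved by combining the inequalities of Caccioppoli and Poincar\'e, which is also how low rank approximations of Green's functions are obtained in~\cite{BH}. Dyadic cubes are taken half-open.

\begin{lemma}[Far fields]\label{L:far}
After decreasing $\alpha>0$ if necessary,
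\begin{gather}
 X_i(\rho')\lesssim(\rho/\rho')^\alpha X_i(\rho)\qquad\text{for }\rho'\ge\rho\ge\rho_i,\label{E:hole}\\
 \sum_{i:\,x_i\in Q}X_i(\rho)^2\lesssim1\qquad\text{for each dyadic cube $Q$ of side $\rho$}.\label{E:pack}
\end{gather}
\end{lemma}

\begin{proof}
\step1 By~\eqref{E:cacc}, $X_i(L\rho)^2\le C\big(X_i(\rho)^2-X_i(L\rho)^2\big)$, that is, $X_i(L\rho)^2\le\frac C{C+1}X_i(\rho)^2$. Iterating gives~\eqref{E:hole}. This is the hole-filling argument of~\cite{Wid}.

\step2 Let $Z(\rho)$ be the supremum over $Q$ of the sum in~\eqref{E:pack}, and let $t\le d^{-1/2}$ be a power of two. For a dyadic cube $Q$ of side $\rho$ define
\[
 y_Q(v)^2:=\rho^{-2}\sum_{Q'}|Q'|\,|v_{Q'}-v_Q|^2 .
\]
Here $v_Q$ denotes the mean value, and $Q'$ runs over the $\lesssim t^{-d}$ dyadic cubes of side $t\rho$ within distance $L\rho$ of $Q$. By Poincar\'e's inequality, each functional $v\mapsto\rho^{-1}|Q'|^{1/2}(v_{Q'}-v_Q)$ has norm $\lesssim1$ with respect to $\na\cdot$. Bessel's inequality therefore gives
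\[
 \sum_iy_Q(\varphi_i)^2\lesssim t^{-d}.
\]
Let $x_i\in Q$ and $\rho_i\le\rho$. The cubes $Q'$ that meet the annulus $D$ cover it and lie outside $B(x_i,\rho)$. Poincar\'e's inequality on these cubes shows that $Y\lesssim tX_i(\rho)+y_Q(\varphi_i)$. By~\eqref{E:cacc},
\[
 X_i(L\rho)^2\lesssim tX_i(\rho)^2+t^{-1}y_Q(\varphi_i)^2 .
\]
We sum over these $i$, and use~\eqref{E:sep} for the indices with $\rho_i>\rho$. A dyadic cube of side $L\rho$ consists of $L^d$ cubes $Q$, so
\[
 Z(L\rho)\le C\big(tZ(\rho)+t^{-d-1}\big)
\]
with $C$ independent of $t$. Fix $t$ with $Ct\le\frac12$. For $\rho\le\min_i\rho_i$ we have $Z(\rho)\lesssim1$ by~\eqref{E:sep}, and~\eqref{E:pack} follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:incr}]
Let $b_i$ be the inner sum. Assign to $K\in\HH\cap\FF(\Tau^i)$ the smallest $\rho\ge\rho_i$ with $\dist(K,x_i)\le2L\rho$. Then $\rho=\rho_i$ or $\dist(K,x_i)>L\rho$, and $h_K\le C_0\rho$ by~\eqref{E:grading}. For $r\ge0$ and a dyadic cube $Q$ of side $\rho$ put
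\[
 n_r(Q):=\#\big\{K\in\HH:\ \dist(K,Q)\le2L\rho,\ \ 2^{-r-1}<h_K/(C_0\rho)\le2^{-r}\big\}.
\]
For fixed $r$, each $K$ is counted for one value of $\rho$ and boundedly many cubes. Together with a volume count, this gives
\[
 \sum_Qn_r(Q)\lesssim\#\HH,\qquad n_r(Q)\lesssim2^{dr},
\]
where the sum extends over the dyadic cubes of all sizes. Let $Q_i(\rho)$ be the dyadic cube of side $\rho$ containing $x_i$. By~\eqref{E:far} and the Cauchy--Schwarz inequality,
\[
 b_i\lesssim\sum_{r\ge0}2^{-\alpha r}b_{i,r},\qquad b_{i,r}:=\sum_{\rho\ge\rho_i}X_i(\rho)\,n_r(Q_i(\rho))^{1/2}.
\]
From~\eqref{E:hole} we get $b_{i,r}\lesssim2^{dr/2}$. If $b_{i,r}\ne0$, let $\bar\rho$ be the radius of its first nonzero term. Again by~\eqref{E:hole}, the terms with $\rho\ge2^{dr/(2\alpha)}\bar\rho$ add up to $\lesssim X_i(\bar\rho)$, which is at most that first term. There are $\lesssim1+r$ other nonzero terms, so
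\[
 b_{i,r}^2\lesssim(1+r)\sum_{\rho\ge\rho_i}X_i(\rho)^2\,n_r(Q_i(\rho)).
\]
Summing over $i$ with~\eqref{E:pack} gives $\sum_ib_{i,r}^2\lesssim(1+r)\#\HH$. The two bounds for $b_{i,r}$ yield
\[
 \Big(\sum_ib_i^p\Big)^{1/p}\lesssim(\#\HH)^{1/p}\sum_{r\ge0}(1+r)^{1/p}\,2^{-\alpha r+dr(1/2-1/p)}.
\]
It suffices to choose $p_0>2$ with $d(1/2-1/p_0)<\alpha$.
\end{proof}

We draw two consequences. In the first, each element is evaluated at its own time.

\begin{corollary}\label{C:max}
Let $\Tau_k\le\Tau_{k+1}\le\dots$ be any nested meshes in $\TT$. Let $\HH\subset\FF$ be finite, and for each $K\in\HH$ let $m(K)\ge k$ satisfy $K\in\Tau_{m(K)}$. Then, for $z\in H^1_0(\Omega)$,
\begin{equation}\label{E:max1}
 \sum_{K\in\HH}|R_{m(K)}z-R_kz|_K\lesssim(\#\HH)^{1/2}\na{z-R_kz}.
\end{equation}
If in addition $z$ has a load and $\HH\subset\FF(\UU)$ for some $\UU\in\TT$, then
\begin{equation}\label{E:max2}
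 \sum_{K\in\HH}\eta_{\Tau_{m(K)}}(z;K)\lesssim(\#\HH)^{1/2}\big(\na{z-R_kz}+\eta_\UU(z)\big).
\end{equation}
\end{corollary}

\begin{proof}
Join the meshes involved by a chain of elementary steps starting at $\Tau_k$. Write $R_{\Tau^i}z-R_{\Tau^{i-1}}z=c_i\varphi_i$, where $c_i$ is the norm of the left-hand side. Then $\sum_ic_i^2\le\na{z-R_kz}^2$. Since $K\in\FF(\Tau^i)$ whenever $\Tau^i\le\Tau_{m(K)}$, the sum in~\eqref{E:max1} is at most $\sum_ic_ib_i$, and Theorem~\ref{T:incr} with $p=2$ applies. For~\eqref{E:max2} we use
\[
 \eta_{\Tau_{m(K)}}(z;K)\le\eta(F,R_\UU z;K)+|R_kz-R_\UU z|_K+|R_{m(K)}z-R_kz|_K .
\]
The first two terms are summed by the Cauchy--Schwarz inequality and~\eqref{E:inv}, on $\UU$ and on $\Tau_k\vee\UU$ respectively.
\end{proof}

The second consequence is a form of the \emph{estimator concentration} of Diening and Storn~\cite{DS}. They derive it for the Laplacian from fractional Sobolev stability of the Ritz projection, and the final rearrangement argument is the same as theirs.

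\begin{corollary}\label{C:comp}
For each $\delta>0$ there is $C_\delta$ such that, for $\Tau\le\Tau_*$, $\tau>0$ and $z$ with a load,
\[
 \Big(\sum_{K\in\Tau}\min\{\eta_\Tau(z;K),\tau\}^2\Big)^{1/2}\le C_\delta\,\tau\,(\#\Tau_*-\#\Tau)^{1/2}+\eta_{\Tau_*}(z)+\delta\,\eta_\Tau(z).
\]
\end{corollary}

\begin{proof}
Put $S:=\#\Tau_*-\#\Tau$, $e:=R_{\Tau_*}z-R_\Tau z$ and $\beta:=1/2-1/p_0$. At most $S$ elementary steps lead from $\Tau$ to $\Tau_*$. Decompose $e$ as in the previous proof. Theorem~\ref{T:incr} with $p=p_0$ and H\"older's inequality give, for $\HH\subset\Tau_*$,
\[
 \sum_{K\in\HH}|e|_K\lesssim(\#\HH)^{1/2-\beta}S^\beta\na e .
\]
So the $n$-th largest of the numbers $|e|_K$, $K\in\Tau\cap\Tau_*$, is $\lesssim n^{-1/2-\beta}S^\beta\eta_\Tau(z)$. After the $\Lambda S$ largest are removed, the rest have $\ell^2$-norm $\lesssim\Lambda^{-\beta}\eta_\Tau(z)$. Choose the integer $\Lambda$ so that this norm is at most $\delta\eta_\Tau(z)$. On the removed elements, and on the at most $S$ elements of $\Tau\setminus\Tau_*$, bound the minimum by $\tau$. On the others bound it by $\eta_{\Tau_*}(z;K)+|e|_K$.
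\end{proof}

\section{A maximal inequality for the discrete eigenpairs}\label{S:max}

Corollary~\ref{C:max} concerns a fixed function, whereas $z_m$ changes with $m$. If $\lambda$ is multiple, its main part $v_m$ need not even converge. The conclusion nevertheless survives.

\begin{theorem}[Maximal inequality]\label{T:max}
Let $\UU\in\TT$ and $\varepsilon>0$ with $\sigma(\UU)\le\varepsilon$. Let $\HH\subset\FF(\UU)$ be finite, and for each $K\in\HH$ let $m(K)$ satisfy $K\in\Tau_{m(K)}$ and $\na{e_{m(K)}}\le\varepsilon$. Then
\[
 \sum_{K\in\HH}\eta_{m(K)}(K)\lesssim\varepsilon\,(\#\HH)^{1/2}.
\]
\end{theorem}

The motion inside $E$ is handled by a lemma from linear algebra.

\begin{lemma}\label{L:path}
Let $m$ range over a finite interval of integers. Let $\tn\cdot_m$ be Euclidean norms on an $n$-dimensional space, nonincreasing in $m$, and let $x_m$ be vectors in it. Put
\[
 V^2:=\max_{m_0<\dots<m_r}\Big(\tn{x_{m_0}}_{m_0}^2+\sum_{i=1}^r\tn{x_{m_i}-x_{m_{i-1}}}_{m_i}^2\Big),
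\]
the maximum being over chains of any length $r\ge0$. Then there are finitely many vectors $\phi_\nu$ and indices $k_\nu$ such that
\[
 \sum_\nu\tn{\phi_\nu}_{k_\nu}^2\le C(n)V^2,
\]
and each $x_m$ is a linear combination, with coefficients in $[-1,1]$, of at most $n$ vectors $\phi_\nu$ with $k_\nu\le m$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial.

\step1 Divide the interval into consecutive blocks $I_0,I_1,\dots$ as follows. If a block starts at $k$, the next one starts at the first $m$ with $\tn\cdot_m\le\frac12\tn\cdot_k$ on the whole space. Let $V_l$ be the quantity $V$ of the block $I_l$. We claim that $\sum_lV_l^2\le9V^2$.

Choose a maximizing chain in each block, with first index $a_l$. Concatenating the chains shows that all their difference terms add up to at most $V^2$. Put $t_l:=\tn{x_{a_l}}_{a_l}$. Put $s_l:=\tn{x_{a_l}-x_{a_{l-2}}}_{a_l}$ for $l\ge2$, and $s_l:=t_l$ for $l<2$. The chains of even and of odd $l$ give $\sum s_l^2\le2V^2$. For $l\ge2$ we have $\tn\cdot_{a_l}\le\frac12\tn\cdot_{a_{l-2}}$, so $t_l\le s_l+\frac12t_{l-2}$. Hence $\sum t_l^2\le8V^2$, which proves the claim.

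\step2 Consider one block $I_l$, with first index $k$ and last index $k'$. By construction there is $\phi$ with $\tn\phi_{k'}=1$ and $\tn\phi_k\le2$. Let $c(x)$ be the scalar product of $x$ and $\phi$ belonging to $\tn\cdot_{k'}$, and let $\Pi x:=x-c(x)\phi$. For $m\in I_l$,
\[
 |c(x)|\le\tn x_m,\qquad\tn{\Pi x}_m\le3\tn x_m .
\]
In particular $|c(x_m)|\le V_l$. We select the vector $V_l\phi$, with index $k$. The vectors $\Pi x_m$, $m\in I_l$, lie in a space of dimension $n-1$, and their quantity $V$ is at most $3V_l$. We add the vectors that the induction hypothesis provides for them. Summing over the blocks gives the lemma with $C(n)=9\,(4+9C(n-1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:max}]
\step1 We first write $v_m$ as the solution of a least squares problem. For $\xi=(\zeta,y)\in H^1_0(\Omega)\times E$, with $\|\xi\|^2:=\na\zeta^2+\na y^2$, let $x_m(\xi)$ minimize
\[
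 \Phi_m(x):=\na{(1-R_m)(x+\zeta)}^2+\na{\varepsilon x-y}^2,\qquad x\in E .
\]
The map $\xi\mapsto x_m(\xi)$ is linear and continuous. The minimizer is characterized by
\[
 P(1-R_m)(x+\zeta)+\varepsilon(\varepsilon x-y)=0 .
\]
Since $(1-R_m)(v_m+\zeta_m)=e_m$, it follows that
\begin{equation}\label{E:ls}
 v_m=x_m(\zeta_m,y_m),\qquad y_m:=\varepsilon v_m+\varepsilon^{-1}Pe_m .
\end{equation}
If $\na{e_m}\le\varepsilon$, then $\na{y_m}\lesssim\varepsilon$ by~\eqref{E:errors}.

\step2 Next we fix $\xi$ and write $x_m=x_m(\xi)$. The norms $\tn x_m^2:=\na{x-R_mx}^2+\varepsilon^2\na x^2$ on $E$ are nonincreasing in $m$, and so are the functions $\Phi_m$. Moreover $\Phi_m(x)=\Phi_m(x_m)+\tn{x-x_m}_m^2$. Hence, for $m<m'$,
\[
 \tn{x_m}_m^2\le\|\xi\|^2-\Phi_m(x_m),\qquad\tn{x_{m'}-x_m}_{m'}^2\le\Phi_m(x_m)-\Phi_{m'}(x_{m'}).
\]
These bounds telescope, so Lemma~\ref{L:path} applies on $0\le m\le\max_Km(K)$ with $V\le\|\xi\|$.

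Let $\HH_\nu$ be the set of $K\in\HH$ for which $\phi_\nu$ occurs in the representation of $x_{m(K)}$. Then $\sum_\nu\#\HH_\nu\le\dim E\cdot\#\HH$. Since $\eta_\UU(\phi_\nu)\le\sigma(\UU)\nb{\phi_\nu}\lesssim\varepsilon\na{\phi_\nu}$, estimate~\eqref{E:max2} gives
\[
 \sum_{K\in\HH}\eta_{\Tau_{m(K)}}(x_{m(K)};K)\lesssim\sum_\nu(\#\HH_\nu)^{1/2}\tn{\phi_\nu}_{k_\nu}\lesssim(\#\HH)^{1/2}\|\xi\| .
\]
Define the continuous seminorms
\[
 p_K(\xi):=\eta_{\Tau_{m(K)}}(x_{m(K)}(\xi);K)+|R_{m(K)}\zeta|_K .
\]
Using also~\eqref{E:max1} with $k=0$, and~\eqref{E:inv} for $R_0\zeta$, we arrive at
\begin{equation}\label{E:pK}
 \sum_{K\in\HH}p_K(\xi)\lesssim(\#\HH)^{1/2}\|\xi\|\qquad\text{for every fixed }\xi .
\end{equation}

\step3 Finally we let $\xi$ depend on $K$, by the classical device of random signs. Let $(\xi_n)$ enumerate the pairs $(\mu_i^{-1}\psi_i,0)$ and the pairs $(0,y)$ with $y$ in an orthonormal basis of $E$. This family is orthogonal, and $\sum_n\|\xi_n\|^2\lesssim1$ by~\eqref{E:weyl}. Thus $\Xi:=\sum_n\pm\xi_n$, with independent uniform signs, satisfies $\|\Xi\|\lesssim1$.

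Let $K\in\HH$ and $m=m(K)$. We have $\zeta_m=\sum_ia(w_m,\psi_i)\mu_i^{-1}\psi_i$ and $\na{w_m}\lesssim\varepsilon$. Therefore $(\zeta_m,y_m)=\sum_nc_n\xi_n$ with $\sum_nc_n^2\lesssim\varepsilon^2$. By the Hahn--Banach theorem there is a linear functional $l$ with $|l|\le p_K$ and $l(\zeta_m,y_m)=p_K(\zeta_m,y_m)$. The inequalities of Cauchy--Schwarz and Khintchine give
\[
 p_K(\zeta_m,y_m)\lesssim\varepsilon\Big(\sum_nl(\xi_n)^2\Big)^{1/2}\lesssim\varepsilon\,\mathbb E|l(\Xi)|\le\varepsilon\,\mathbb E\,p_K(\Xi).
\]
Since $d\le3$, we also have $h_K\|\BB w_m\|_K\lesssim|K|^{2/3}\|w_m\|_{L^6(\Omega)}\lesssim\varepsilon|K|^{2/3}$. By~\eqref{E:ls},
\[
 \eta_m(K)\le p_K(\zeta_m,y_m)+h_K\|\BB w_m\|_K\lesssim\varepsilon\big(\mathbb E\,p_K(\Xi)+|K|^{2/3}\big).
\]
Sum over $K\in\HH$, using~\eqref{E:pK} and $\sum_{K\in\FF}|K|^{4/3}\lesssim\sum_{n\ge0}2^{-n/3}$.
\end{proof}

\section{Counting the marked elements}\label{S:count}

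We now bound the number of elements that are marked before the accuracy of a mesh $\UU$ is reached. The first step combines an upper and a lower estimate involving the thresholds.

\begin{lemma}\label{L:count}
Let $\UU\in\TT$.
\begin{enumerate}
\item[(i)] Let $I$ be a nonempty finite set of indices. If $\sigma(\UU)\lesssim\varepsilon$ and $\na{e_m}\lesssim\varepsilon$ for all $m\in I$, then
\[
 \sum_{m\in I}\#(\MM_m\cap\FF(\UU))\lesssim\varepsilon^2/\min_{m\in I}\tau_m^2 .
\]
\item[(ii)] If $\sigma(\UU)\lesssim\eta_m$, then $\#\MM_m\le\eta_m^2/\tau_m^2\lesssim\#\UU$.
\item[(iii)] If $\varepsilon>0$ and $\sigma(\UU)\le\varepsilon$, then $\sum_{m:\,\varepsilon<\eta_m\le2\varepsilon}\#\MM_m\lesssim\#\UU$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $\HH$ be the union of the disjoint sets $\MM_m\cap\FF(\UU)$, and let $m(K)$ be the step at which $K$ is marked. Theorem~\ref{T:max}, applied with a multiple of $\varepsilon$, gives $\#\HH\cdot\min_I\tau_m\lesssim\varepsilon(\#\HH)^{1/2}$.

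For (ii), \eqref{E:M2} and~\eqref{E:conc} give
\[
 \gamma\eta_m\le\tau_m\big(\#\Bi(\UU^{(n)})\big)^{1/2}+Cq^n\eta_m .
\]
Fix $n$ with $Cq^n\le\gamma/2$, and recall that $\#\UU^{(n)}\le C^n\#\UU$.

For (iii), at most $\#\UU$ marked elements lie in $\Bi(\UU)$. By (ii), all thresholds involved satisfy $\tau_m^2\gtrsim\varepsilon^2/\#\UU$, so (i) bounds the number of the others.
\end{proof}

Summing (iii) over dyadic values of $\varepsilon$ is enough for optimal rates. For instance optimality we must not pay for the whole of $\UU$ at every level of accuracy. We pay instead only for the part of $\UU$ that the algorithm resolves next.

\begin{theorem}[Number of marked elements]\label{T:count}
Suppose that $\lambda$ is simple, or that~\eqref{E:M3} holds, or that $\AAA$ and $\BB$ are piecewise polynomial on $\Tau_0$. Put $\varepsilon_m:=\eta_m$ if $\lambda$ is simple, and $\varepsilon_m:=\na{e_m}$ otherwise. Then, for every $\UU\in\TT$,
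\[
 \sum_{m:\ \varepsilon_m>\sigma(\UU)}\#\MM_m\lesssim\#\UU .
\]
\end{theorem}

\begin{proof}
It suffices to treat an arbitrary finite set $I$ of indices with $\varepsilon_m>\sigma(\UU)$. Let $\err_\Tau(z)$ stand for $\eta_\Tau(z)$ if $\lambda$ is simple, and for $\na{z-R_\Tau z}$ otherwise. Thus $\varepsilon_m=\err_{\Tau_m}(z_m)$ and $\na{e_m}\lesssim\varepsilon_m\lesssim\eta_m$. By~\eqref{E:rel} and Lemma~\ref{L:meet},
\begin{equation}\label{E:err}
 \err_{\Tau_*}\lesssim\err_\Tau\quad\text{if }\Tau\le\Tau_*,\qquad\err_{\Tau\wedge\Tau'}\lesssim\err_\Tau+\err_{\Tau'} .
\end{equation}

\step1 There is $\kappa_0>0$ such that
\begin{equation}\label{E:thr}
 \Tau_*\ge\Tau_m,\quad\err_{\Tau_*}(z_m)\le\kappa_0\varepsilon_m\qquad\Longrightarrow\qquad\varepsilon_m^2/\tau_m^2\lesssim\#\Tau_*-\#\Tau_m .
\end{equation}
Indeed, suppose first that $\lambda$ is simple or that the coefficients are piecewise polynomial. The hypothesis then implies $\eta_{\Tau_*}(z_m)\lesssim\kappa_0\eta_m$, in the second case by~\eqref{E:eff}. For small $\kappa_0$ the conclusion follows from~\eqref{E:M2} and Corollary~\ref{C:comp} with $\delta=\gamma/4$. In the remaining case take $\kappa_0=\frac12$. By~\eqref{E:rel} and~\eqref{E:M3},
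\[
 \tfrac34\varepsilon_m^2\le\na{R_{\Tau_*}z_m-u_m}^2\lesssim\tau_m^2\,\#(\Tau_m\setminus\Tau_*)\le\tau_m^2(\#\Tau_*-\#\Tau_m).
\]

\step2 We shall fix a small $\kappa>0$, then a large $n$, and then a small $\nu>0$, all independent of $\UU$ and $I$. Hidden constants in this proof do not depend on these three parameters. Put $\GG:=\GG_n$ and $\WW:=\UU^{(n)}$. By Theorem~\ref{T:decay} and~\eqref{E:zeta}, if $n$ is large enough in terms of $\kappa$, then for $m\in I$
\begin{equation}\label{E:W}
 \err_\WW(z_m)\le\kappa\varepsilon_m,\qquad\err_\Tau(\zeta_m)\le Cq^n\varepsilon_m\le\tfrac14\kappa\varepsilon_m\quad\forall\,\Tau\ge\GG .
\end{equation}

Call $m\in I$ \emph{regular} if $\MM_m\subset\FF(\GG)$ and $\tau_m\le\nu\varepsilon_m$. The first condition fails for at most $\#\GG$ indices, and each of them marks $\lesssim\#\UU$ elements by Lemma~\ref{L:count}(ii). If the second fails, \eqref{E:conc} shows that $\MM_m\subset\Bi(\UU^{(n')})$, for some $n'$ determined by $\nu$. Hence the irregular indices together mark at most $C(n,\nu)\#\UU$ elements.

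Group the regular indices into the classes $2^i<\varepsilon_m\le2^{i+1}$. From each nonempty class pick an index with the smallest threshold, and let $I_*$ be the set of these indices. By Lemma~\ref{L:count}(i), the regular indices mark
\[
 \lesssim\#\UU+\sum_{m\in I_*}\varepsilon_m^2/\tau_m^2
\]
elements. It remains to bound this sum.

\step3 For $m\in I_*$ let $m'\ge m$ be the first index with $\err_{\Tau_{m'}\vee\GG}(z_m)\le\kappa\varepsilon_m$, and put
\[
 \Tau_*:=\Tau_m\vee\big((\Tau_{m'}\vee\GG)\wedge\WW\big),\qquad\SSS_m:=\big(\Bi(\WW)\cap\Bi(\Tau_{m'})\big)\setminus\Bi(\Tau_m).
\]
If there is no such index, put $\Tau_*:=\Tau_m\vee\WW$ and $\SSS_m:=\Bi(\WW)\setminus\Bi(\Tau_m)$. In both cases~\eqref{E:err} and~\eqref{E:W} give $\err_{\Tau_*}(z_m)\lesssim\kappa\varepsilon_m$. We fix $\kappa$ so small that~\eqref{E:thr} applies. Since $\Bi(\Tau_*)\setminus\Bi(\Tau_m)\subset\SSS_m\cup\Bi(\GG)$,
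\[
 \nu^{-2}\le\varepsilon_m^2/\tau_m^2\lesssim\#\SSS_m+\#\GG .
\]
For $\nu$ small in terms of $n$ the last term is absorbed, and $\varepsilon_m^2/\tau_m^2\lesssim\#\SSS_m$.

All the sets $\SSS_m$ lie in $\Bi(\WW)$, and $\#\WW\le C^n\#\UU$. The theorem therefore follows once we bound the cardinality of $I_K:=\{m\in I_*:K\in\SSS_m\}$ uniformly in $K$. Let $I_K\neq\emptyset$, $t:=\max I_K$ and $\Tau:=\Tau_t\vee\GG$. Since $K\notin\Bi(\Tau_t)$, each $m\in I_K$ satisfies $m\le t$, and $t<m'$ if $m'$ exists. Hence $\err_\Tau(z_m)>\kappa\varepsilon_m$, and by~\eqref{E:W}
\begin{equation}\label{E:static}
 \err_\Tau(v_m)\ge\tfrac34\kappa\varepsilon_m\qquad\forall m\in I_K .
\end{equation}

\step4 Let $\lambda$ be simple and $u\in M(\lambda)$. For $m,l\in I_K$, \eqref{E:static} and~\eqref{E:simple} give $\kappa\varepsilon_m\lesssim\eta_\Tau(u)\lesssim\varepsilon_l$. The indices in $I_K$ belong to different dyadic classes, so $\#I_K\le C(\kappa)$.

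\step5 Let $\lambda$ be multiple, so that $\varepsilon_m=\na{e_m}$. We show that the unit vectors $e_m/\varepsilon_m$, $m\in I_K$, are almost orthogonal, although each has a substantial component in one space of bounded dimension.

Let $\Pi$ be the orthogonal projection onto $(1-R_\Tau)E$. This space is orthogonal to $\VV_\Tau$, which contains $u_m$. Thus $\Pi e_m=(1-R_\Tau)v_m+\Pi(1-R_\Tau)\zeta_m$. By~\eqref{E:static} and~\eqref{E:W},
\begin{equation}\label{E:proj}
 \na{\Pi e_m}\ge\tfrac12\kappa\varepsilon_m .
\end{equation}
Let $m<l$ belong to $I_K$. Since $e_l$ is orthogonal to $u_m$,
\[
 a(e_m,e_l)=a(v_m,Pe_l)+a(\zeta_m-R_\GG\zeta_m,e_l)+a(R_\GG\zeta_m,R_{\Tau_l\vee\GG}z_l-u_l).
\]
We bound the three terms in modulus. The first is $\lesssim\lambda_l-\lambda\lesssim\min\{\varepsilon_m,\varepsilon_l\}^2$, by~\eqref{E:errors} and $\lambda_l\le\lambda_m$. The second is $\lesssim q^n\varepsilon_m\varepsilon_l$ by~\eqref{E:W}. The third is $\lesssim\varepsilon_m\,\eta_l(\Bi(\GG))$ by~\eqref{E:rel}. As $l$ is regular, \eqref{E:M1} gives $\eta_l(\Bi(\GG))\lesssim\nu(\#\GG)^{1/2}\varepsilon_l$. If $i$ and $i'$ are the classes of $m$ and $l$, we obtain
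\[
 \frac{|a(e_m,e_l)|}{\varepsilon_m\varepsilon_l}\lesssim2^{-|i-i'|}+\vartheta,\qquad\vartheta:=q^n+\nu(\#\GG)^{1/2}.
\]
So the Gram matrix of the vectors $e_m/\varepsilon_m$ has norm $\lesssim1+\vartheta\,\#I_K$. Testing these vectors with an orthonormal basis of the range of $\Pi$ and using~\eqref{E:proj},
\[
 \tfrac14\kappa^2\,\#I_K\le\sum_{m\in I_K}\varepsilon_m^{-2}\na{\Pi e_m}^2\lesssim\dim E\,\big(1+\vartheta\,\#I_K\big).
\]
We choose $n$, and then $\nu$, so that $\vartheta$ is a sufficiently small multiple of $\kappa^2$. Then $\#I_K\lesssim\kappa^{-2}$, which completes the proof.
\end{proof}

\section{Main result and concluding remarks}\label{S:main}

We can now prove the main result for the whole class of markings of Section~\ref{S:loop}. It contains Theorem~\ref{T:intro}.

\begin{theorem}\label{T:main}
Let the marking satisfy~\eqref{E:M1} and~\eqref{E:M2}, with or without the safeguard. Then conclusion (b) of Theorem~\ref{T:intro} holds. Conclusion (a) holds if $\lambda$ is simple, or~\eqref{E:M3} is satisfied, or $\AAA$ and $\BB$ are piecewise polynomial on $\Tau_0$. Statement (c) applies to both.
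\end{theorem}

\begin{proof}
\step1 For (a), apply Theorem~\ref{T:count} to $\UU^{(n)}$. If $\varepsilon_m>\sigma(\UU^{(n)})$ for all $m<k$, then~\eqref{E:closure} gives $\#\Tau_k<C(n)\#\UU$. Thus, if $\#\Tau_k\ge C(n)\#\UU$, there is $m<k$ with
\[
 \na{e_m}\lesssim\varepsilon_m\le\sigma(\UU^{(n)})\lesssim q^n\sigma(\UU).
\]
Now use~\eqref{E:errors} and $\lambda_k\le\lambda_m$, and fix $n$ so that $q^n$ compensates the hidden constants.

\step2 For (b), let $k\ge1$ and $\underline\eta:=\min_{m<k}\eta_m$. For each $\varepsilon\lesssim1$ there is $\UU$ with $\sigma(\UU)\le\varepsilon$ and $\#\UU=O(\varepsilon^{-1/s})$. Sum Lemma~\ref{L:count}(iii) over the powers of two with $\underline\eta/2\le\varepsilon\le\sup_m\eta_m$. By~\eqref{E:closure}, $\#\Tau_k=O(\underline\eta^{-1/s})$. The claim follows from~\eqref{E:errors}.

\step3 For (c) it suffices to show that, for all $m\le k$, we have $\eta_k\le C\eta_m$ if $\lambda$ is simple, and $\na{e_k}\le C\na{e_m}$ if the meshsize tends to zero. All these numbers are positive, so we may assume that $k$ is large.

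Let $\lambda$ be simple and $u\in M(\lambda)$. By~\eqref{E:zeta} and~\eqref{E:simple},
\[
 \eta_k(\FF(\GG_n))\lesssim\eta_{\Tau_k}(u)+q^n\eta_k\lesssim\eta_m+q^n\eta_k\qquad\text{for every }n .
\]
Let $n'\ge n$. For large $k$ we have $\MM_k\subset\FF(\GG_{n'})$, and hence $\tau_k\lesssim\eta_m+q^{n'}\eta_k$. By~\eqref{E:M1},
\[
 \eta_k\lesssim\eta_m+q^n\eta_k+(\#\GG_n)^{1/2}\big(\eta_m+q^{n'}\eta_k\big).
\]
Choosing first $n$ and then $n'$ large, we absorb both terms with $\eta_k$.

If the meshsize tends to zero, then for every $n$ we have $\Tau_k\ge\GG_n$ for large $k$. By Lemma~\ref{L:split},
\[
 \na{e_k}^2=a(v_k,Pe_k)+a(\zeta_k-R_k\zeta_k,e_k)\lesssim(\lambda_k-\lambda)+q^n\na{e_k}^2 .
\]
For large $n$ this gives $\na{e_k}^2\lesssim\lambda_k-\lambda\le\lambda_m-\lambda\lesssim\na{e_m}^2$.
\end{proof}

\begin{remark}
If the meshsize tends to zero, then $\lambda=\mu_j$. The safeguard enforces this, because $\FF$ contains only finitely many simplices above any given size. Without it, the same follows from the Non-Degeneracy Assumption of~\cite{GMZ}, which states that no eigenfunction is a polynomial of degree $\le\ell$ on a nonempty open set. Their argument applies unchanged: on an element that is never bisected, any accumulation point of $(u_k)$ in $M(\lambda)$ would be such a polynomial.
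\end{remark}

For piecewise polynomial coefficients the comparison can be expressed through the eigenvalues alone.

\begin{corollary}\label{C:eig}
Let $\AAA$ and $\BB$ be piecewise polynomial on $\Tau_0$, let the marking satisfy~\eqref{E:M1} and~\eqref{E:M2}, and suppose that $\lambda=\mu_j<\mu_{j+1}$. Then there is $C$ such that
\[
 \lambda_{j,\Tau_k}\le\lambda_{j,\UU}\qquad\text{for all $k$ and all $\UU\in\TT$ with }C\,\#\UU\le\#\Tau_k .
\]
\end{corollary}

\begin{proof}
Let $u\in M(\lambda)$. The load $\lambda\BB u$ differs from the piecewise polynomial $\lambda\BB R_\UU u$ by $\lesssim\na{u-R_\UU u}$ in $L^2(\Omega)$. So~\eqref{E:eff} gives $\eta_\UU(u)\lesssim\na{u-R_\UU u}$.

Put $\delta:=\lambda_{j,\UU}-\lambda$. The span of the first $j$ discrete eigenfunctions on $\UU$ contains a subspace $W$ of dimension $\dim E$ that is orthogonal to all $\psi_i$ with $\mu_i<\lambda$. For $w\in W$,
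\[
 (1-\lambda/\mu_{j+1})\na{w-Pw}^2\le\na w^2-\lambda\nb w^2\le\delta\nb w^2 .
\]
If $\delta$ is small, $P$ therefore maps $W$ onto $E$ with a uniformly bounded inverse, and $\na{u-R_\UU u}^2\lesssim\delta$. Otherwise this bound is trivial. Hence $\sigma(\UU^{(n)})^2\lesssim q^{2n}\delta$. Apply conclusion (a) to $\UU^{(n)}$, for a fixed large $n$.
\end{proof}

Source problems are covered by a simpler instance of the same argument, and there the constant is uniform in the data.

\begin{theorem}[Source problems]\label{T:source}
Let $f\in L^2(\Omega)$ and let $z$ have the load $(f,0)$. Run the loop with $u_k:=R_kz$, the indicators $\eta_{\Tau_k}(z;K)$, and a marking that satisfies~\eqref{E:M1} and~\eqref{E:M2}. There is $C$, depending only on $\Omega$, $\Tau_0$, $\AAA$, $\ell$ and $\gamma$, such that
\[
 \eta_{\Tau_k}(z)\le\eta_\UU(z)\qquad\text{for all $k$ and all $\UU\in\TT$ with }C\,\#\UU\le\#\Tau_k .
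\]
\end{theorem}

\begin{proof}
Put $z_m=v_m=u:=z$, $\zeta_m:=0$ and $\sigma(\UU):=\eta_\UU(z)$. Then~\eqref{E:zeta} is trivial, \eqref{E:conc} is~\eqref{E:decay1}, and~\eqref{E:simple} is contained in~\eqref{E:rel}. Theorem~\ref{T:max} reduces to~\eqref{E:max2} with $k=\min_Km(K)$. These are the only properties of the eigenvalue problem used in Lemma~\ref{L:count} and in the case of Theorem~\ref{T:count} with $\varepsilon_m=\eta_m$. As in the proof of Theorem~\ref{T:main}, $\#\Tau_k\ge C(n)\#\UU$ implies $\eta_m\lesssim q^n\eta_\UU(z)$ for some $m<k$. Finally, $\eta_k\lesssim\eta_m$ by~\eqref{E:rel}, and we fix $n$ large.
\end{proof}

We end with what the results do not assert.

\begin{remark}
The constant in (a) is independent of $k$ and $\UU$, and it depends on the particular run only through $\lambda$ and $C_*$. By~\eqref{E:spec}, $C_*$ is controlled by the relative distance of the numbers $\lambda_k$ from the eigenvalues other than $\lambda$. It can be large if the iteration starts near a wrong eigenvalue. The constant in (c) also depends on an initial part of the run. We thus make no claim about the length of the preasymptotic phase.
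\end{remark}

\begin{remark}
Two cases remain open. For D\"orfler's strategy with a multiple eigenvalue and coefficients that are not piecewise polynomial, we have proved optimal rates but not instance optimality. The reason is that Step~5 in the proof of Theorem~\ref{T:count} controls energy errors and not oscillations. Also, if $\lambda$ is multiple and the meshsize does not tend to zero, our eigenfunction bounds concern the best iterate so far. The bounds for $\lambda_k-\lambda$ always concern the current iterate.
\end{remark}

\begin{thebibliography}{CKNS08}
\small

\bibitem[BH03]{BH} M.~Bebendorf and W.~Hackbusch, \emph{Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients}, Numer. Math. \textbf{95} (2003).

\bibitem[BHP17]{BHP} A.~Bespalov, A.~Haberl, and D.~Praetorius, \emph{Adaptive FEM with coarse initial mesh guarantees optimal convergence rates for compactly perturbed elliptic problems}, Comput. Methods Appl. Mech. Engrg. \textbf{317} (2017).

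\bibitem[BDD04]{BDD} P.~Binev, W.~Dahmen, and R.~DeVore, \emph{Adaptive finite element methods with convergence rates}, Numer. Math. \textbf{97} (2004).

\bibitem[BD16]{BD} A.~Bonito and A.~Demlow, \emph{Convergence and optimality of higher-order adaptive finite element methods for eigenvalue clusters}, SIAM J. Numer. Anal. \textbf{54} (2016).

\bibitem[CG12]{CG} C.~Carstensen and J.~Gedicke, \emph{An adaptive finite element eigenvalue solver of asymptotic quasi-optimal computational complexity}, SIAM J. Numer. Anal. \textbf{50} (2012).

\bibitem[CKNS08]{CKNS} J.~M. Casc\'on, C.~Kreuzer, R.~H. Nochetto, and K.~G. Siebert, \emph{Quasi-optimal convergence rate for an adaptive finite element method}, SIAM J. Numer. Anal. \textbf{46} (2008).

\bibitem[DHZ15]{DHZ} X.~Dai, L.~He, and A.~Zhou, \emph{Convergence and quasi-optimal complexity of adaptive finite element computations for multiple eigenvalues}, IMA J. Numer. Anal. \textbf{35} (2015).

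\bibitem[DXZ08]{DXZ} X.~Dai, J.~Xu, and A.~Zhou, \emph{Convergence and optimal complexity of adaptive finite element eigenvalue computations}, Numer. Math. \textbf{110} (2008).

\bibitem[DGS11]{DGS} A.~Demlow, J.~Guzm\'an, and A.~H. Schatz, \emph{Local energy estimates for the finite element method on sharply varying grids}, Math. Comp. \textbf{80} (2011).

\bibitem[DKS16]{DKS} L.~Diening, C.~Kreuzer, and R.~Stevenson, \emph{Instance optimality of the adaptive maximum strategy}, Found. Comput. Math. \textbf{16} (2016).

\bibitem[DS26]{DS} L.~Diening and J.~Storn, \emph{Optimal AFEM convergence for any bulk parameter smaller than one}, arXiv:2610.39719 (2026).

\bibitem[DST23]{DST} L.~Diening, J.~Storn, and T.~Tscherpel, \emph{Grading of triangulations generated by bisection}, arXiv:2305.05742 (2023).

\bibitem[Gal15]{Gal} D.~Gallistl, \emph{An optimal adaptive FEM for eigenvalue clusters}, Numer. Math. \textbf{130} (2015).

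\bibitem[GMZ09]{GMZ} E.~M. Garau, P.~Morin, and C.~Zuppa, \emph{Convergence of adaptive finite element methods for eigenvalue problems}, Math. Models Methods Appl. Sci. \textbf{19} (2009); arXiv:0803.0365.

\bibitem[IP21]{IP} M.~Innerberger and D.~Praetorius, \emph{Instance-optimal goal-oriented adaptivity}, Comput. Methods Appl. Math. \textbf{21} (2021).

\bibitem[Li26]{Li} Y.~Li, \emph{Rate optimality of AFEM with maximum marking}, arXiv:2611.03387 (2026).

\bibitem[Ste07]{Ste07} R.~Stevenson, \emph{Optimality of a standard adaptive finite element method}, Found. Comput. Math. \textbf{7} (2007).

\bibitem[Ste08]{Ste08} R.~Stevenson, \emph{The completion of locally refined simplicial partitions created by bisection}, Math. Comp. \textbf{77} (2008).

\bibitem[Vee16]{Vee} A.~Veeser, \emph{Approximating gradients with continuous piecewise polynomial functions}, Found. Comput. Math. \textbf{16} (2016); arXiv:1402.3945.

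\bibitem[Ver96]{Ver} R.~Verf\"urth, \emph{A review of a posteriori error estimation and adaptive mesh-refinement techniques}, Wiley--Teubner, 1996.

\bibitem[WBY26]{WBY} S.~Wang, H.~Bi, and Y.~Yang, \emph{Adaptive FEM with optimal convergence rate for non-self-adjoint eigenvalue problems}, arXiv:2603.12973 (2026).

\bibitem[Wid71]{Wid} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. \textbf{5} (1971).

\end{thebibliography}

\end{document}
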